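\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\op{m}}}
\newcommand{\SL}{\op{SL}}
\newcommand{\SH}{\op{SH}}
\newcommand{\K}{\op{K}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\Div}{\op{Div}}
\newcommand{\et}{\text{\rm\'et}}

\begin{document}

\title{Optimal injective stability for the K-groups of smooth affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $A$ be a smooth affine algebra of dimension $d\geq 5$ over an algebraically closed field of characteristic zero. We show that stably elementary matrices over $A$ of size $n\geq d-1$ are elementary, and that this can fail in size $d-2$. More generally, the $i$-th unstable Karoubi--Villamayor group of $A$ injects into $\K_i(A)$ as soon as $n\geq\max(d-1,(d+i)/2)$, and this bound is optimal for every $i\geq 1$. Over a perfect field of cohomological dimension $c$ whose characteristic is zero or large enough, injectivity holds with $d+c$ in place of $d$.
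\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The injective stability problem, which goes back to Bass, Milnor and Serre \cite{BMS}, asks from which size on a stably elementary matrix has to be elementary. For smooth affine algebras, the known bounds are as follows, cf.~\cite{Vaserstein}, \cite{RvdK} and \cite[\S 7]{FRS}.

\begin{theorem}[Vaserstein, Rao--van der Kallen, Fasel--Rao--Swan]
\label{thm:known}
Let $A$ be a smooth affine algebra of dimension $d\geq 3$ over a perfect field $k$ in which $(d+1)!$ is invertible. The map $\SL_n(A)/\op{E}_n(A)\to\op{SK}_1(A)$ is injective for $n\geq d+2$. It is injective for $n\geq d+1$ if $k$ is a $C_1$-field, and for $n\geq d$ if $k$ is algebraically closed.
\end{theorem}

For $\K_2$, the general bound is $n\geq d+3$, by van der Kallen \cite{vdK} and Suslin--Tulenbaev \cite{ST}. For Volodin's higher K-groups, Suslin \cite{SuslinStability} obtained the bound $n\geq d+i+1$. Recent work on the problem has concentrated on relative and symplectic $\K_1$-groups, cf.~\cite{Gupta} and \cite{BC}; the latter paper also gives an account of its history.

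The purpose of this paper is to determine the optimal bounds. To treat all degrees at once, we use the unstable Karoubi--Villamayor groups
\[
\K_i(n,A):=\pi_{i-1}\SL_n(A[\Delta^\bullet]),\qquad i\geq 1.
\]
Let $A$ be smooth over a field. Then $\K_1(n,A)=\SL_n(A)/\op{E}_n(A)$ for $n\geq 3$ by \cite{Vorst}, and $\K_2(n,A)$ is the kernel of $\op{St}_n(A)\to\op{E}_n(A)$ for $n\geq 5$ by \cite{LSV}. The colimit over $n$ is $\op{SK}_1(A)$ for $i=1$, and it is Quillen's group $\K_i(A)$ for $i\geq 2$. The main result is the following, cf.~Theorems~\ref{thm:positive} and \ref{thm:negative}.

\begin{theorem}
\label{thm:main}
Let $k$ be a perfect field of finite cohomological dimension $c$. Let $i\geq 1$ and $n\geq 2$, and assume that $n!$ is invertible in $k$.
\begin{enumerate}
\item If $d+c\leq\min(n+1,2n-i)$, then $\K_i(n,A)\to\K_i(n+1,A)$ is injective for every smooth affine $k$-algebra $A$ of dimension $d$.
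\item Assume that $n\geq 3$, that $\op{cd}_\ell(k)=c$ for some prime $\ell$ dividing $n$, and that $c-1\leq i\leq 2n-2-c$. If $d+c>\min(n+1,2n-i)$, then this map fails to be injective for some smooth affine $k$-algebra of dimension $d$.
\end{enumerate}
\end{theorem}

Thus, over an algebraically closed field of characteristic zero and for $d\geq 5$, injective stability for $\K_i$ begins exactly at
\[
n=\max\left(d-1,\left\lceil\frac{d+i}{2}\right\rceil\right).
\]
For $\K_1$ the optimal bound is $d-1$ over $\mathbb{C}$, it is $d$ over $\mathbb{C}(T)$, and it is $d+1$ over $p$-adic and totally imaginary number fields. For $\K_2$ over $\mathbb{C}$ and $d\geq 7$, the bound $d+3$ drops to the optimal value $d-1$. These consequences are discussed in Section~\ref{sec:consequences}.

We sketch the argument. The kernel of the stabilization map is a quotient of the $i$-th homotopy group of the space of motivic maps from $X=\op{Spec}A$ to $\A^{n+1}\setminus\{0\}$. Suslin's theorem on factorial rows shows that the image of a self-map of degree $n!$ of the target dies in this quotient. So one needs a divisibility statement, as in \cite{RvdK} and \cite{FRS}. In our range, however, it involves many homotopy sheaves of $\A^{n+1}\setminus\{0\}$ which have not been computed. We avoid computing them. The Goodwillie tower resolves the sphere by $S^1$-spectra of weight at least $n+1$, and a theorem of Bachmann \cite{Bachmann} resolves those by $\mathbb{P}^1$-spectra of such weights. The slice tower then leads to motivic cohomology with finite coefficients in weights at least $d+c$, where Artin's vanishing theorem applies. Effectivity was used to control obstructions for vector bundles by Asok, Bachmann and Hopkins \cite{ABH}, and our stable vanishing result, Lemma~\ref{lem:stable}, follows the method of Levine's comparison theorem \cite{LevineComparison}.

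There are two families of counterexamples, one for each term of the minimum. The first uses hypersurface complements with a non-divisible zero-cycle, of the kind introduced by Mohan Kumar \cite{MohanKumar}. The technique of detecting the resulting maps to spheres by a motivic cohomology class modulo an integer is taken from Wendt \cite{Wendt}. For examples which limit injective stability for symplectic $\K_1$, see \cite{Gupta}. The second family uses torsion line bundles.

\section{Recollection on unstable K-groups and motivic towers}
\label{sec:prelims}

Throughout, $k$ is a perfect field of characteristic $\neq 2$, of exponential characteristic $p$ and of finite cohomological dimension $c$. Sheaves are Nisnevich sheaves on smooth $k$-schemes, and $\op{L}$ denotes motivic localization. For a motivic space or $S^1$-spectrum $E$, we write $E(X)$ for its space or spectrum of sections over $X$. A spectrum is \emph{$t$-connective} if its homotopy groups vanish in degrees $<t$. We put $\op{S}^{a,b}=\op{S}^{a-b}\wedge\Gm^{\wedge b}$, and $\op{H}^{a,b}$ is motivic cohomology, with integral coefficients unless others are indicated.

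Two standard facts will be used repeatedly. The functor $E\mapsto E(X)$ on motivic spectra is exact and preserves colimits. If $E$ is a $t$-connective sheaf of spaces or spectra and $\dim X=d$, then $E(X)$ is $(t-d)$-connective.

\subsection{Representability and factorial rows}
\label{sec:rep}

For $n\geq 2$, let
\[
\Sph=\op{L}(\A^{n+1}\setminus\{0\})\simeq\op{S}^{2n+1,n+1}.
\]
This space is $(n-1)$-connected \cite{Morel}. Let $X=\op{Spec}A$ be smooth and affine. By \cite[Theorems 2.4.2 and 3.3.1]{AHW}, the map $\SL_n(A[\Delta^\bullet])\to(\op{L}\SL_n)(X)$ is an equivalence, and taking the first row gives a fiber sequence $\op{L}\SL_n\to\op{L}\SL_{n+1}\to\Sph$. Hence there is an exact sequence
\begin{equation}
\label{eq:les}
\K_{i+1}(n+1,A)\xrightarrow{\rho}\pi_i\Sph(X)\to\K_i(n,A)\to\K_i(n+1,A)\xrightarrow{\rho}\pi_{i-1}\Sph(X).
\end{equation}
The stabilization map on $\K_i$ is injective if and only if the left-hand map is surjective. This is automatic for $n\geq\dim X+i+1$, since then $\pi_i\Sph(X)=0$.

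Let $\op{Q}$ be the affine quadric $\sum_{j=0}^nx_jy_j=1$. The projection to the $x$-coordinates gives an equivalence $\op{L}\op{Q}\simeq\Sph$. By Suslin's theorem \cite{SuslinRows}, there is a morphism $\op{Q}\to\SL_{n+1}$ with first row $(x_0^{n!},x_1,\dots,x_n)$. After multiplication on the left by a constant matrix, it preserves base points. Therefore the pointed map
\[
\mu\colon\Sph\to\Sph,\qquad(x_0,\dots,x_n)\mapsto(x_0^{n!},x_1,\dots,x_n),
\]
factors through the first row map $\op{L}\SL_{n+1}\to\Sph$.

The endomorphism ring of the $S^1$-spectrum $\Sigma^\infty\Sph$ is $\op{GW}(k)$ by \cite[Corollary 6.43]{Morel}, and the class of $\mu$ has rank $n!$. The field $k$ is not formally real, so elements of rank zero in $\op{GW}(k)$ are nilpotent. Expanding $(n!-\mu)^e=0$, we find $\nu\in\op{GW}(k)$ and $e\geq 1$ with
\begin{equation}
\label{eq:degree}
\mu\nu=\nu\mu=(n!)^e.
\end{equation}

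\subsection{Effective spectra}
\label{sec:effective}

Let $\SH^{S^1}(q)$ and $\SH(q)$ be the localizing subcategories of motivic $S^1$-spectra and $\mathbb{P}^1$-spectra generated by the objects $U_+\wedge\Gm^{\wedge q}$ with $U$ smooth. Each has a $t$-structure whose non-negative part is generated by these objects under colimits and extensions. The objects of $\SH^{S^1}(q)_{\geq 0}$ are $0$-connective sheaves of spectra, by Morel's stable connectivity theorem. Let $\omega$ be the functor taking a $\mathbb{P}^1$-spectrum to its underlying $S^1$-spectrum. We need the following facts.

\begin{enumerate}
\item[(E1)] The functor $\Omega^q_{\Gm}$, from $\SH^{S^1}(q)$ to $S^1$-spectra with the usual $t$-structure, is conservative and $t$-exact. The functor $\omega$ restricts to a $t$-exact functor $\SH(q)\to\SH^{S^1}(q)$. See \cite[\S 6]{BY} and \cite[\S 2]{LevineConvergence}.
\item[(E2)] For $q\geq 3$, stabilization induces an equivalence $\SH^{S^1}(q)^\heartsuit\to\SH(q)^\heartsuit$, cf.~\cite[\S 4]{Bachmann}. By (E1) and adjunction, its inverse is $\omega$.
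\end{enumerate}

We write $f_t$ and $s_t$ for the effective covers and slices of a $\mathbb{P}^1$-spectrum, and $\mathbf{1}$ for the sphere spectrum. Let $\ell\neq p$ be a prime.

\begin{enumerate}
\item[(E3)] For $t\geq 0$, the spectrum $s_t(\mathbf{1})/\ell$ is a finite sum of spectra $\Sigma^{b,t}\op{H}\Z/\ell$ with $b\geq 0$. This follows from the description of the slices of $\mathbf{1}[1/p]$ by the Adams--Novikov $E_2$-term, cf.~\cite[Theorem 2.12]{RSO}.
\item[(E4)] Let $E$ be in the thick subcategory generated by smooth projective varieties, let $F/k$ be finitely generated, and let $\Pi$ denote the homotopy sheaf of some fixed bidegree. For every $t$, the map $\Pi(f_{t'}E)(F)[1/p]\to\Pi(f_tE)(F)[1/p]$ is zero for $t'\gg t$. This is Levine's convergence theorem \cite[\S 7]{LevineConvergence}.
\end{enumerate}

After localization at $\ell$, the suspension spectrum of any smooth variety $U$ lies in the thick subcategory generated by smooth projective varieties \cite[Appendix B]{LYZ}. Hence (E4) applies to $E=\Sigma^\infty U_+/\ell$.

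\subsection{The Goodwillie tower}

The Goodwillie tower of the identity on pointed spaces consists of functors $P_j$ which commute with filtered colimits, with $P_0=\ast$ and $P_1=\Omega^\infty\Sigma^\infty$. There are natural fiber sequences
\[
\Omega^\infty\left(\partial_j\wedge\Sigma^\infty Z^{\wedge j}\right)_{h\Sigma_j}\to P_jZ\to P_{j-1}Z,
\]
where the spectrum underlying $\partial_j$ is a finite wedge of spheres of dimension $1-j$. If $Z$ is $s$-connected with $s\geq 1$, then $Z\to P_jZ$ is $((j+1)s+1)$-connected. For all this, see \cite{Goodwillie,Johnson}. We will use the following motivic version.

\begin{lemma}
\label{lem:tower}
There is a tower of pointed motivic spaces $\mathcal{P}_j$ under $\Sph$, natural for pointed self-maps of $\Sph$, with the following properties.
\begin{enumerate}
\item We have $\mathcal{P}_0=\ast$, and the fiber of $\mathcal{P}_j\to\mathcal{P}_{j-1}$ is $\Omega^\infty\mathcal{D}_j$, where $\mathcal{D}_j$ is the motivic $S^1$-spectrum $(\partial_j\wedge\Sigma^\infty\Sph^{\wedge j})_{h\Sigma_j}$.
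\item For every smooth variety $X$, the connectivity of $\Sph(X)\to\mathcal{P}_j(X)$ tends to infinity with $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply $P_j$ to the sections of $\Sph$ and sheafify. On stalks this gives the Goodwillie towers of the stalks of $\Sph$, which are simply connected. We obtain a tower of simply connected sheaves whose layers are the infinite loop spaces of $2$-connective sheaves of spectra. The fibers of the maps from $\Sph$ to the stages become arbitrarily highly connected. Let $\mathcal{P}_j$ be the motivic localization of the $j$-th stage.

The functor $\op{L}$ preserves connectivity, and it preserves fiber sequences with simply connected base, cf.~\cite[Theorems 6.38 and 6.53]{Morel} and \cite[\S 2]{AWW}. In particular, it takes the deloopings of a $2$-connective sheaf of spectra to an $\Omega$-spectrum, so it commutes with $\Omega^\infty$ on such sheaves. This proves (1). It also shows that the fibers of $\Sph\to\mathcal{P}_j$ become arbitrarily highly connected, which gives (2).
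\end{proof}

\section{Cohomological analysis of spectra of large weight}
\label{sec:vanishing}

In this section, we fix a prime $\ell\neq p$ and a smooth affine $k$-scheme $X$ of dimension $d$, and we put
\[
N=d+c.
\]
We say that a motivic $S^1$-spectrum $E$ \emph{satisfies $\Div_\ell(t)$} if $E(X)/\ell$ is $t$-connective. Equivalently, multiplication by $\ell$ on $\pi_bE(X)$ is surjective for $b\leq t-1$ and injective for $b\leq t-2$. This property is preserved by colimits and extensions, and suspension increases $t$ by one. The goal of the section is the following result.

\begin{proposition}
\label{prop:vanishing}
If $q\geq\max(N,3)$, then every object of $\SH^{S^1}(q)_{\geq 0}$ satisfies $\Div_\ell(q-N)$.
\end{proposition}

We first establish the corresponding statements for motives and for $\mathbb{P}^1$-spectra. Square brackets denote morphisms of $\mathbb{P}^1$-spectra, and we omit $\Sigma^\infty$ inside them.

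\begin{lemma}
\label{lem:motives}
Let $U$ be smooth. Then $[X_+,\Sigma^{a,w}\op{H}\Z/\ell\wedge U_+]=0$ for $w\geq N$ and $a>N$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.8]{HKO}, the group is $\op{Hom}(M(X),M(U)(w)[a])$ in $\op{DM}(k,\Z/\ell)$. We claim that, for $w\geq N$ and all $a$, it maps isomorphically to the corresponding group of morphisms of \'etale motives.

The motive $M(U)$ lies in the thick subcategory generated by motives of smooth projective varieties \cite{Bondarko}. So it suffices to prove the claim for $U$ smooth and projective of pure dimension $u$. By duality, the comparison map is then
\[
\op{H}^{a+2u,w+u}(X\times U,\Z/\ell)\to\op{H}^{a+2u}_{\et}(X\times U,\mu_\ell^{\otimes(w+u)}).
\]
Let $\epsilon$ be the map from the \'etale site of $X\times U$ to its Zariski site. The norm residue theorem \cite{Voevodsky} gives $\Z/\ell(w+u)\simeq\tau_{\leq w+u}R\epsilon_*\mu_\ell^{\otimes(w+u)}$. By Artin's vanishing theorem, every affine open subset of $X\times U$ has \'etale $\ell$-cohomological dimension at most $d+u+c\leq w+u$. Therefore the truncation has no effect, and the claim follows.

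By rigidity \cite[Lecture 9]{MVW}, the \'etale motive of an arbitrary smooth $U$ is the complex $C$ of Galois modules dual to $R\Gamma_{\et}(U_{\bar k},\Z/\ell)$. This is a bounded complex with cohomology in degrees $\leq 0$. Our group is thus $\op{H}^a_{\et}(X,C\otimes\mu_\ell^{\otimes w})$. It vanishes for $a>N$, again by Artin's theorem.
\end{proof}

\begin{lemma}
\label{lem:stable}
If $q\geq N$ and $M\in\SH(q)_{\geq 0}$, then $\omega M$ satisfies $\Div_\ell(q-N)$.
\end{lemma}

\begin{proof}
The functor $M\mapsto(\omega M)(X)$ is exact and preserves colimits, so it suffices to treat the generators $M=\Sigma^{q,q}\Sigma^\infty U_+$. Put $E=\Sigma^\infty U_+/\ell$. We have to show that every $z\in[X_+,\Sigma^{a,q}E]$ with $a>N$ is zero. We can assume that $X$ is connected.

Consider the tower $f_t(\mathbf{1})\wedge E$, $t\geq 0$, which starts with $E$. By (E3) and Lemma~\ref{lem:motives}, the groups $[X_+,\Sigma^{a,q}s_t(\mathbf{1})\wedge E]$ all vanish. Hence $z$ lifts to every stage of the tower. The spectrum $f_t(\mathbf{1})\wedge E$ is $t$-effective, so its map to $E$ factors through $f_tE$. Thus $z$ lies in the image of
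\[
G_t:=[X_+,\Sigma^{a,q}f_tE]\to G_0=[X_+,\Sigma^{a,q}E]
\]
for every $t$. It remains to see that this map is zero for large $t$.

Let $\Pi_{j,t}$ be the sheaf associated with $V\mapsto[V_+,\Sigma^{a-j,q}f_tE]$. Note that $p$ is invertible on it. The descent spectral sequence gives $G_t$ a natural filtration with $d+1$ graded pieces, which are subquotients of $\op{H}^j_{\op{Nis}}(X,\Pi_{j,t})$ for $0\leq j\leq d$. Given $t$, (E4) provides $t'>t$ such that the maps $\Pi_{j,t'}\to\Pi_{j,t}$, $0\leq j\leq d$, vanish at the generic point of $X$.

These sheaves are strictly $\A^1$-invariant. So their sections inject into the generic stalk, and their Zariski and Nisnevich cohomology groups agree \cite{Morel}. It follows that the maps vanish on the small Zariski site of $X$, and hence on cohomology. Therefore $G_{t'}\to G_t$ is zero on graded pieces. A composition of $d+1$ such maps is zero.
\end{proof}

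\begin{proof}[Proof of Proposition~\ref{prop:vanishing}]
Let $E\in\SH^{S^1}(q)_{\geq 0}$, and consider its truncations for the $t$-structure on $\SH^{S^1}(q)$. The spectrum $(\tau_{\geq j}E)(X)$ is $(j-d)$-connective, so $\tau_{\geq j}E$ satisfies $\Div_\ell(q-N)$ for large $j$. By (E2), the object $\tau_{<j}E$ is a finite extension of objects $\Sigma^b\omega M_b$ with $b\geq 0$ and $M_b\in\SH(q)^\heartsuit$. These satisfy $\Div_\ell(q-N)$ by Lemma~\ref{lem:stable}.
\end{proof}

\begin{corollary}
\label{cor:layers}
Let $n\geq 2$ and $N\leq n+1$. For every $j\geq 1$, the spectrum $\Sigma^\infty\Sph^{\wedge j}$ satisfies $\Div_\ell(j(2n+1)-N)$, and $\mathcal{D}_j$ satisfies $\Div_\ell(2nj+1-N)$.
\end{corollary}

\begin{proof}
We have $\Sph^{\wedge j}\simeq\Sigma^{jn}\Gm^{\wedge j(n+1)}$, so the first claim is Proposition~\ref{prop:vanishing} with $q=j(n+1)$. Smashing with $\partial_j$ lowers connectivity by $j-1$, and homotopy orbits preserve it. This gives the second claim.
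\end{proof}

\section{Injective stability: the range of injectivity}
\label{sec:positive}

We now combine the divisibility of the layers with Suslin's factorial rows. Outside the stable range, the self-map $\mu$ need not act on homotopy groups by multiplication with its degree. For this reason we study it one layer at a time.

\begin{proposition}
\label{prop:selfmap}
Let $n\geq 2$ with $n!$ invertible in $k$. Let $X$ be smooth affine of dimension $d$, with $N=d+c\leq n+1$. Then $\mu_*\colon\pi_b\Sph(X)\to\pi_b\Sph(X)$ is surjective for $1\leq b\leq 2n-N$ and bijective for $1\leq b<2n-N$.
\end{proposition}

\begin{proof}
Fix $j\geq 1$. Put $E=\Sigma^\infty\Sph^{\wedge j}$ and $t=j(2n+1)-N$. Corollary~\ref{cor:layers} applies to every prime dividing $n!$. Hence multiplication by $n!$ on $\pi_bE(X)$ is surjective for $b\leq t-1$ and injective for $b\leq t-2$. By \eqref{eq:degree}, both compositions of $\mu^{\wedge j}$ with $\nu^{\wedge j}$ equal $(n!)^{ej}$. So $\mu^{\wedge j}$ is surjective and injective in the same ranges. In other words, if $C_j$ is the cofiber of $\mu^{\wedge j}\colon E\to E$, then $C_j(X)$ is $t$-connective.

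The cofiber of the map induced by $\mu$ on $\mathcal{D}_j(X)$ is $(\partial_j\wedge C_j(X))_{h\Sigma_j}$. This spectrum is $(2nj+1-N)$-connective, and in particular $(2n+1-N)$-connective. So the fiber of $\mu$ on the space $\Omega^\infty\mathcal{D}_j(X)$ is $(2n-N-1)$-connected.

Let $F_j$ be the fiber of $\mu\colon\mathcal{P}_j(X)\to\mathcal{P}_j(X)$ over the base point. We have just shown that the fiber of $F_j\to F_{j-1}$ is $(2n-N-1)$-connected. Since $F_0=\ast$, all $F_j$ are $(2n-N-1)$-connected. By Lemma~\ref{lem:tower}(2), the same holds for the fiber of $\mu\colon\Sph(X)\to\Sph(X)$. The claim follows from the long exact homotopy sequence.
\end{proof}

\begin{theorem}
\label{thm:positive}
Let $n\geq 2$ with $n!$ invertible in $k$, and let $i\geq 1$. Let $X=\op{Spec}A$ be smooth of dimension $d$, with $d+c\leq\min(n+1,2n-i)$. Then $\K_i(n,A)\to\K_i(n+1,A)$ is injective. If $i\geq 2$, it is split injective, and
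\[
\K_i(n+1,A)\cong\K_i(n,A)\oplus\pi_{i-1}\Sph(X).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:selfmap}, the map $\mu_*$ is surjective on $\pi_i\Sph(X)$. Since $\mu$ factors through the first row map, the left-hand map in \eqref{eq:les} is surjective. This proves injectivity. For $i\geq 2$, the map $\mu_*$ is bijective on $\pi_{i-1}\Sph(X)$. The same factorization then gives a section of the right-hand map in \eqref{eq:les}, whose source is abelian.
\end{proof}

\section{Injective stability: counterexamples outside the range}
\label{sec:negative}

In this section, $n$, $i$ and $\ell$ satisfy the assumptions of Theorem~\ref{thm:main}(2). The smallest value of $d+c$ not covered by Theorem~\ref{thm:positive} is $n+2$ if $i\leq n-1$, and it is $2n+1-i$ if $i\geq n$. We construct an example in each case, using the same obstruction for both.

The examples are defined over a finite extension $K$ of $k$, and we regard them as smooth affine $k$-schemes. We choose $K$ such that it contains $\mu_{\ell^2}$ and $\K^{\op{M}}_c(K)/\ell$ contains a non-zero symbol. We can moreover require $K$ to contain any given finite extension of $k$. Indeed, every finite extension of $k$ has $\ell$-cohomological dimension $c$, so it has a finite extension $K$ with $\op{H}^c(K,\Z/\ell)\neq 0$. The norm residue theorem then provides the symbol.

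\subsection{A Chern class obstruction}

The fundamental class $\Sph\to\op{K}(\Z(n+1),2n+1)$ induces a homomorphism
\[
\op{cl}\colon\pi_i\Sph(X)\to\op{H}^{2n+1-i,n+1}(X).
\]
For $X=W\times\Gm$, with $t$ the coordinate on $\Gm$, the target decomposes as
\[
\op{H}^{2n+1-i,n+1}(W)\oplus\op{H}^{2n-i,n}(W)\cdot t.
\]

\begin{proposition}
\label{prop:criterion}
Let $W$ be smooth affine and $X=\op{Spec}A=W\times\Gm$. Assume that $z\in\op{H}^{2n-i,n}(W)$ is not divisible by $n$ and that $z\cdot t$ lies in the image of $\op{cl}$. Then $\K_i(n,A)\to\K_i(n+1,A)$ is not injective.
\end{proposition}

\begin{proof}
By \eqref{eq:les}, it suffices to show that $z\cdot t$ is not in the image of $\op{cl}\circ\rho$. The cofiber of ${\op{B}}\SL_n\to{\op{B}}\SL_{n+1}$ is the Thom space of the universal bundle. The Thom class restricts to the fundamental class on $\Sigma\Sph$ and to $c_{n+1}$ on ${\op{B}}\SL_{n+1}$. Consequently, the fundamental class pulls back on $\SL_{n+1}$ to the looping of $\pm c_{n+1}$. So the image of $\op{cl}\circ\rho$ is contained in the image of the Chern class homomorphism
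\[
c_{n+1}\colon\K_{i+1}(X)=\K_{i+1}(W)\oplus\K_i(W)\cdot t\to\op{H}^{2n+1-i,n+1}(X).
\]
Classes coming from the first summand have no $t$-component.

For the second summand, we recall the proof of the usual product formula. View $\gamma\in\K_i(W)$ as a virtual bundle of rank zero on $\Sigma^iW_+$. Under $\Sigma\Gm\simeq\mathbb{P}^1$, the product $\gamma\cdot t$ corresponds to $\pm\gamma\otimes(\mathcal{O}(1)-1)$. With $h=c_1(\mathcal{O}(1))$ we have $h^2=0$, and therefore
\[
c_{n+1}(\gamma\otimes\mathcal{O}(1))=c_{n+1}(\gamma)-n\,c_n(\gamma)h.
\]
Since $i\geq 1$, we are working on a suspension, where Chern classes are additive. Hence $c_{n+1}(\gamma\cdot t)=\pm n\,c_n(\gamma)\cdot t$. So the $t$-component of every class in the image of $c_{n+1}$ is divisible by $n$.
\end{proof}

\subsection{Examples from zero-cycles}

Assume $i\leq n-1$ and put $m=n-i\geq 1$. We first choose a base $B$.
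\begin{itemize}
\item If $c\geq 1$, let $B=\op{Spec}K$ and $e=c-1$, and choose a non-zero symbol $\{a,b_1,\dots,b_e\}$ in $\K^{\op{M}}_c(K)/\ell$.
\item If $c=0$, let $B=\op{Spec}K[a,a^{-1}]$ for a variable $a$, and let $e=0$.
\end{itemize}
In both cases $e\leq i$ and $\dim B-e=1-c$. Moreover, $\{a,b_1,\dots,b_e\}$ is non-zero in $\K^{\op{M}}_{e+1}(F)/\ell$, where $F$ is the function field of $B$.

Choose a power $r>m$ of $\ell$. Let $g(x_0,\dots,x_m)$ be the norm of $x_0+x_1\alpha+\dots+x_m\alpha^m$ from $\mathcal{O}(B)[\alpha]/(\alpha^r-a)$ to $\mathcal{O}(B)$. This form takes the place of the recursively defined polynomials in \cite{MohanKumar}. The complement $U=\mathbb{P}^m_B\setminus\op{V}(g)$ is smooth and affine, and it contains the section $x=[1:0:\dots:0]$.

\begin{lemma}
\label{lem:cycle}
The class $[x]\cdot b_1\cdots b_e\in\op{H}^{2m+e,m+e}(U)$ is not divisible by $\ell$.
\end{lemma}

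\begin{proof}
Let $F'/F$ be a field extension in which $a$ is not an $\ell$-th power. Then $T^r-a$ is irreducible over $F'$; for $\ell=2$ this uses $\mu_4\subset K$. So $g$ has no non-trivial zero over $F'$. Therefore $a$ is an $\ell$-th power in the residue field of every point of $\op{V}(g)_F$.

Restrict the class to the generic fiber $U_F$, which has dimension $m$. By the Gersten resolution, the group $\op{H}^{2m+e,m+e}(U_F)$ is the cokernel of the residue map
\[
\bigoplus_C\K^{\op{M}}_{e+1}(F(C))\to\bigoplus_y\K^{\op{M}}_e(F(y)),
\]
where $C$ runs through the integral curves and $y$ through the closed points of $U_F$. Define a homomorphism from the second sum to $\K^{\op{M}}_{e+1}(F)/\ell$ by
\[
\theta\big((u_y)_y\big)=\sum_y\op{N}_{F(y)/F}(\{a\}\cdot u_y).
\]
For an element of $\K^{\op{M}}_{e+1}(F(C))$, the corresponding sum over all closed points of the closure of $C$ in $\mathbb{P}^m_F$ vanishes by Weil reciprocity. The points on $\op{V}(g)$ contribute zero, because $a$ is an $\ell$-th power there. Thus $\theta$ factors through the cokernel. It takes our class to $\pm\{a,b_1,\dots,b_e\}\neq 0$.
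\end{proof}

Let $W=U\times\Gm^{i-e}$, with coordinates $t_1,\dots,t_{i-e}$ on the torus. Its dimension is $\dim B+m+i-e=n+1-c$. Multiplication by $t_1\cdots t_{i-e}$ embeds the cohomology of $U$ as a direct summand in that of $W$. So the class
\[
z=[x]\cdot b_1\cdots b_e\cdot t_1\cdots t_{i-e}\in\op{H}^{2m+i,m+i}(W)=\op{H}^{2n-i,n}(W)
\]
is not divisible by $\ell$, and hence not by $n$.

The normal bundle of $x$ is trivial. Homotopy purity therefore gives a map $U_+\to U/(U\setminus x)\to\op{S}^{2m,m}$ with class $[x]$. On $X=W\times\Gm$, take the smash product of this map with the $i+1$ units $b_1,\dots,b_e,t_1,\dots,t_{i-e},t$, and suspend $i$ times. The result is a map
\[
\Sigma^iX_+\to\Sigma^i\op{S}^{2m,m}\wedge\Gm^{\wedge(i+1)}\simeq\Sph
\]
with class $\pm z\cdot t$. Proposition~\ref{prop:criterion} now yields the first family of examples.

\begin{proposition}
\label{prop:first}
If $i\leq n-1$, there is a smooth affine $k$-algebra $A$ of dimension $n+2-c$ for which $\K_i(n,A)\to\K_i(n+1,A)$ is not injective.
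\end{proposition}

\subsection{Examples from torsion line bundles}

Now assume $n\leq i\leq 2n-2-c$. Put $N=2n+1-i$ and $d=N-c$, so that $N\leq n+1$ and $d\geq 3$. In this case we obtain the map to the sphere from the results of Section~\ref{sec:vanishing}.

\begin{lemma}
\label{lem:lifting}
Let $X$ be smooth affine of dimension $d$. Every class in $\op{H}^{N,n+1}(X)$ which is killed by $\ell$ lies in the image of $\op{cl}\colon\pi_i\Sph(X)\to\op{H}^{N,n+1}(X)$.
\end{lemma}

\begin{proof}
Put $q=n+1$, and let $\mathcal{F}$ be the fiber of the map of $S^1$-spectra
\[
\Sigma^\infty\Gm^{\wedge q}\to\omega\Sigma^{q,q}\op{H}\Z.
\]
Since $\op{H}\Z$ is effective, $\mathcal{F}$ belongs to $\SH^{S^1}(q)$ by (E1). After applying $\Omega^q_{\Gm}$, the source is $0$-connective with $\pi_0=\mathbf{GW}$, the target is the sheaf $\Z$ in degree zero, and the map is the rank. Hence $\Omega^q_{\Gm}\mathcal{F}$ is $0$-connective, and its $\pi_0$ is the fundamental ideal $\mathbf{I}$.

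The Hopf map $\eta\colon\Sigma^\infty\Gm^{\wedge(q+1)}\to\Sigma^\infty\Gm^{\wedge q}$ lifts to $\mathcal{F}$, because $\op{H}^{-1,-1}(k)=0$. On $\pi_0\Omega^q_{\Gm}$, the lift induces the epimorphism $\eta\colon\mathbf{K}^{\op{MW}}_1\to\mathbf{I}$. By (E1), its cofiber lies in $\SH^{S^1}(q)_{\geq 1}$. Proposition~\ref{prop:vanishing}, applied in weights $q+1$ and $q$, now shows that $\mathcal{F}$ satisfies $\Div_\ell(q+1-N)$. So $\Sigma^n\mathcal{F}$ satisfies $\Div_\ell(i+1)$. By Corollary~\ref{cor:layers}, the spectra $\mathcal{D}_j$ with $j\geq 2$ also satisfy $\Div_\ell(i+1)$.

Let $\Phi$ be the fiber of the fundamental class $\Sph\to\op{K}(\Z(q),2n+1)$. This class factors through $\mathcal{P}_1=\Omega^\infty\Sigma^\infty\Sph$. By Lemma~\ref{lem:tower}, the space $\Phi(X)$ is therefore approximated to any given degree by a finite tower with layers $\Omega^\infty\Sigma^n\mathcal{F}(X)$ and $\Omega^\infty\mathcal{D}_j(X)$, $j\geq 2$. Each layer has the following property:
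\begin{center}
$(\ast)$\quad $\pi_i$ is $\ell$-divisible, and $\pi_{i-1}$ has no $\ell$-torsion.
\end{center}
All these groups are abelian, since $i\geq 3$.

Property $(\ast)$ passes from the fiber and base of a fibration to its total space. Indeed, the boundary map from $\pi_i$ of the base to $\pi_{i-1}$ of the fiber goes from an $\ell$-divisible group to a group without $\ell$-torsion. Its kernel is then $\ell$-divisible, and its cokernel has no $\ell$-torsion. We conclude that $\pi_{i-1}\Phi(X)$ has no $\ell$-torsion. The lemma follows from the exact sequence
\[
\pi_i\Sph(X)\to\op{H}^{N,n+1}(X)\to\pi_{i-1}\Phi(X).\qedhere
\]
\end{proof}

It remains to find a torsion class which is not divisible. Let $V\subset\mathbb{P}^2_K$ be the complement of the Fermat curve of degree $\ell$. The groups $\op{Pic}(V)$ and $\op{Pic}(V_{\bar k})$ are cyclic of order $\ell$, generated by the hyperplane class $h$. Choose $v\in\op{H}^{1,1}(V,\Z/\ell)$ with integral Bockstein $h$. We take $K$ large enough that its absolute Galois group acts trivially on $\op{H}^2_{\et}(V_{\bar k},\Z/\ell)$. Let $\{b_1,\dots,b_c\}$ be a non-zero symbol modulo $\ell$, and let $\tau\in\op{H}^{0,1}(K,\Z/\ell)=\mu_\ell$ be a generator.

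Let $W=V\times\Gm^{d-3}$, with coordinates $t_1,\dots,t_{d-3}$ on the torus. Define $z\in\op{H}^{N-1,n}(W)=\op{H}^{2n-i,n}(W)$ to be the integral Bockstein of
\[
v\cdot\tau^{n+2-N}\cdot b_1\cdots b_c\cdot t_1\cdots t_{d-3}\in\op{H}^{N-2,n}(W,\Z/\ell).
\]
Then $\ell z=0$. All factors other than $v$ lift to $\Z/\ell^2$-coefficients, so
\[
z\equiv h\cdot\tau^{n+2-N}\cdot b_1\cdots b_c\cdot t_1\cdots t_{d-3}\pmod\ell.
\]

To see that this is non-zero, split off the torus coordinates and pass to \'etale cohomology, where $\tau$ is invertible. The Hochschild--Serre spectral sequence gives
\[
\op{H}^{c+2}_{\et}(V,\Z/\ell)\cong\op{H}^c(K,\Z/\ell)\otimes\op{H}^2_{\et}(V_{\bar k},\Z/\ell),
\]
and our class corresponds, up to a unit, to $\{b_1,\dots,b_c\}\otimes h$. This element is non-zero, because $\op{Pic}(V_{\bar k})/\ell$ injects into the second factor. Hence $z$ is not divisible by $\ell$, and so not by $n$.

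The scheme $X=W\times\Gm$ has dimension $d$, and $z\cdot t$ lies in the image of $\op{cl}$ by Lemma~\ref{lem:lifting}. Proposition~\ref{prop:criterion} gives the second family.

\begin{proposition}
\label{prop:second}
If $n\leq i\leq 2n-2-c$, there is a smooth affine $k$-algebra $A$ of dimension $2n+1-i-c$ for which $\K_i(n,A)\to\K_i(n+1,A)$ is not injective.
\end{proposition}

Since $A$ is a retract of $A[T]$, a counterexample in one dimension gives counterexamples in all larger dimensions. Propositions~\ref{prop:first} and \ref{prop:second} therefore complete the proof of Theorem~\ref{thm:main}:

\begin{theorem}
\label{thm:negative}
Let $n\geq 3$ with $n!$ invertible in $k$, and assume that $\op{cd}_\ell(k)=c$ for a prime $\ell$ dividing $n$. Let $\max(1,c-1)\leq i\leq 2n-2-c$. For every $d$ with $d+c>\min(n+1,2n-i)$, there is a smooth affine $k$-algebra $A$ of dimension $d$ for which $\K_i(n,A)\to\K_i(n+1,A)$ is not injective.
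\end{theorem}

\section{Consequences for the classical stability bounds}
\label{sec:consequences}

We finally pass from a single stabilization step to the map into stable K-theory.

\begin{corollary}
\label{cor:bound}
Let $i\geq 1$ and $d\geq 0$, and assume that $(d+i)!$ is invertible in $k$. Put
\[
n_0=\max\left(d+c-1,\left\lceil\frac{d+c+i}{2}\right\rceil\right).
\]
\begin{enumerate}
\item For every smooth affine $k$-algebra $A$ of dimension $d$ and every $n\geq\max(2,n_0)$, the map $\K_i(n,A)\to\K_i(A)$ is injective.
\item Assume that $\op{cd}_\ell(k)=c$ for all primes $\ell\neq p$, and that $c\leq i+1$, $d\geq 4$ and $n_0\geq 4$. Then for $n=n_0-1$ this map is not injective for some such $A$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), consider the step from $n'$ to $n'+1$, where $n'\geq n$. It is injective by Theorem~\ref{thm:positive} if $n'\leq d+i$, and by Section~\ref{sec:rep} otherwise.

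For (2), the inequality $c\leq i+1$ gives $n_0\leq d+i$, so $n!$ is invertible. We have $2n\geq d+c+i-2$, and hence $2n-2-c\geq d+i-4\geq i$. Finally, $n<n_0$ means that $d+c>\min(n+1,2n-i)$. So Theorem~\ref{thm:negative} applies.
\end{proof}

The assumption on $\op{cd}_\ell(k)$ holds for algebraically closed fields ($c=0$), for finite fields ($c=1$), for $p$-adic fields and totally imaginary number fields ($c=2$), and for function fields in $c$ variables over $\mathbb{C}$. In degrees one and two, the identifications recalled in the introduction turn Theorem~\ref{thm:main} and Corollary~\ref{cor:bound}(1) into statements about elementary groups and Steinberg groups.

\begin{corollary}
Let $k$ be one of the fields just listed, and let $A$ range over the smooth affine $k$-algebras of dimension $d$.
\begin{enumerate}
\item Assume that $(d+1)!$ is invertible in $k$. For $n\geq\max(3,d+c-1)$, we have
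\[
\op{GL}_n(A)\cap\op{E}(A)=\op{E}_n(A),
\]
and in particular $\op{GL}_n(A)/\op{E}_n(A)$ is abelian. If $c\leq 2$ and $n=d+c-2\geq 3$, the displayed equality fails for some $A$.
\item Assume that $(d+2)!$ is invertible in $k$. For $n\geq\max(5,d+c-1)$, the homomorphism $\op{St}_n(A)\to\op{St}(A)$ is injective. If $c\leq 3$ and $n=d+c-2\geq 5$, it is not injective for some $A$.
\end{enumerate}
\end{corollary}

\begin{remark}
For $c\geq i+2$, the range of Theorem~\ref{thm:positive} is contained in the classical range $n\geq d+i+1$. So the condition $c\leq i+1$ in the counterexamples includes all cohomological dimensions for which we improve on the classical bound.
\end{remark}

\begin{remark}
For $i\geq 3$, the results concern the Karoubi--Villamayor groups. We make no claim about the unstable groups defined by Volodin's construction or by the plus construction. The cases of positive characteristic at most $n$ and of singular algebras are also not covered.
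\end{remark}

\end{document}
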